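\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\F{\mathsf{F}}
\def\u{\mathbf{u}}
\def\I{\mathbb{I}}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\tn{\widetilde{\nabla}}

\begin{document}

\title{Finite-time blow-up of smooth solutions for incompressible viscoelastic flows with strain-softening elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that smooth solutions of the incompressible viscoelastic system in $\R^d$ $(d=2,3)$, with positive viscosity and no external force, can break down in finite time. The result holds for a class of isotropic elastic energies that grow like $|\F|^\alpha$, $0<\alpha<1$. The class contains the softening power-law materials, as well as energies that are Hookean up to any prescribed strain. The initial data are $C_c^\infty$ perturbations of the equilibrium with arbitrarily small energy, and satisfy all the constraints of a deformation gradient. The velocity stays bounded while the elastic stress becomes unbounded. The proof builds an infinite sequence of nested shear layers.
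\end{abstract}

\section{Introduction}

This paper concerns large smooth solutions of the Cauchy problem
\begin{equation}\label{sys}
\begin{cases}
\u_t+\u\cdot\nabla\u-\mu\Delta\u+\nabla p=\nabla\cdot\sigma(\F),\qquad \sigma(\F)=\dfrac{\partial W(\F)}{\partial\F}\F^T,\\
\nabla\cdot\u=0,\\
\F_t+\u\cdot\nabla\F=\nabla\u\,\F,\\
(\u,\F)|_{t=0}=(\u_0,\F_0),
\end{cases}
\end{equation}
in $\R^d$, $d=2,3$. The unknowns are the velocity $\u$, the pressure $p$ and the deformation tensor $\F$. The viscosity $\mu$ is positive and $W$ is the elastic energy. Smooth solutions satisfy the energy law
\begin{equation}\label{energy}
\frac{d}{dt}\int_{\R^d}\Big(\frac12|\u|^2+W(\F)-W(\I)\Big)dx+\mu\|\nabla\u\|_{L^2}^2=0 .
\end{equation}

Near the equilibrium $(0,\I)$ the system is well understood. Small classical solutions are global \cite{LLZ05,CZ,LLZ08}, and small discontinuous data were treated in \cite{HL}. Hu and Wu \cite{HW} obtained decay rates for small solutions and proved weak-strong uniqueness. They work with the Hookean energy $\frac12|\F|^2$ and point out that more general isotropic energies can be allowed. The basic question left open by this theory is whether large smooth solutions stay smooth; see the survey \cite{Lin12} and the continuation criteria in \cite{CM,LMZ}.

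Several results suggest that viscosity prevents singularities even when $W$ is not convex. This is so in one dimension \cite{Da,Pe}. It is also so in the plane for a class of nonconvex energies, when the viscous stress is linear in Lagrangian variables \cite{KLST}. For the Newtonian viscous stress in \eqref{sys}, global regularity in two dimensions is known for integral models with bounded elastic stress \cite{Ch}. Bounded stress corresponds to energies of at most logarithmic growth.

Our aim is to prove that global regularity fails for \eqref{sys} as soon as the energy grows like a small power. More precisely, we prove blow-up from $C_c^\infty$ perturbations of the equilibrium, in both dimensions, when $W(\F)\sim|\F|^\alpha$ with any $\alpha\in(0,1)$ (Theorem \ref{main}). These are exactly the positive exponents for which the power-law materials of Knowles \cite{Kn} soften in shear and lose ellipticity at large strain. Our proof uses the softening in an essential way. It does not settle the case of convex energies, and in particular it does not settle the Hookean case $\alpha=2$.

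The mechanism is as follows. In a region at rest under a large stress $s$, thin shear layers grow at a rate comparable to $s$, whatever their thickness. If the region survives for a time $N/s$, a perturbation of size $e^{-\kappa N}$ becomes of order one. We use wavelengths $e^{-\varepsilon N}$ with $\varepsilon\to0$, so the perturbations are small in every $C^k$ norm. A layer that passes the maximum of the shear stress keeps sliding and builds up a much larger tension. It can be stopped by a second, transversal layer that removes its load. A stopped layer is soft, and it amplifies any residual motion around it. A fixed finite number of stopped layers, each inside the previous one, gains more in stress than it loses in this way. The innermost one is then a new region at rest, and the process can be repeated.

Cascades of layers were introduced by C\'ordoba and Mart\'inez-Zoroa; see \cite{CMZ}. The strategy of passing through exact solutions with convergent initial data, each carrying one more amplified oscillation, comes from OpenAI's construction for the Euler equations \cite{OA}; see also \cite{ABC,Dai,Zh}. Those unforced results concern inviscid equations, while the Navier--Stokes result in \cite{OA} uses a force. We also use high-order approximate solutions in the manner of Grenier \cite{Gr}, an energy for the Lagrangian displacement like the one in \cite{GT}, and the div-curl estimate of \cite{CLMS}.

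Section 2 states the main result. Section 3 contains the estimates for the linearized system. In Section 4 we show how to add one shear layer to a given solution. In Section 5 we choose the layers and prove Theorem \ref{main}.

\section{Preliminaries and main results}

We write $(\nabla\u)_{ij}=\partial_ju_i$, $D_t=\partial_t+\u\cdot\nabla$ and $|\F|^2=\operatorname{tr}\F\F^T$. The norms of $L^2$ and $L^\infty$ are $\|\cdot\|$ and $\|\cdot\|_\infty$. As in \cite{HW}, the data are required to satisfy
\begin{itemize}
\item[(A1)] $\det\F_0=1$ and $\nabla\cdot\u_0=0$,
\item[(A2)] $\nabla\cdot\F_0^T=0$,
\item[(A3)] $\F_{0lj}\partial_l\F_{0ik}=\F_{0lk}\partial_l\F_{0ij}$.
\end{itemize}
The conditions on $\F_0$ say that its columns are commuting, divergence-free fields with determinant one. They are preserved by the third equation of \eqref{sys} for any divergence-free velocity. In particular $|\F|\ge\sqrt d$. On the energy we assume
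\begin{itemize}
\item[(W)] $W(\F)=w(|\F|)$, where $w\in C^\infty([\sqrt d,\infty))$, $w'>0$, and for some $\alpha\in(0,1)$ and $w_0>0$,
\[
\Big|\frac{d^j}{dr^j}\big(w(r)-w_0r^\alpha\big)\Big|\le C_jr^{-j}\qquad(j\ge1).
\]
\end{itemize}
The main example is $W=(b+|\F|^2)^{\alpha/2}$ with $b>-d$.

A solution is called smooth if $(\u,\F-\I)$ is continuous in time with values in every $H^k$. By the usual energy method (cf.\ \cite{LLZ08}), smooth solutions exist locally and are unique. They continue as long as $\|\nabla\u\|_\infty+\|\F\|_\infty$ is bounded, and their $H^k$ norms are controlled by this bound and the data.

\begin{theorem}[Finite-time blow-up]\label{main}
Let $d=2,3$ and $\mu>0$, and assume {\rm(W)}. For every $\eta>0$ there are $T\in(0,\eta)$ and data with $\u_0,\F_0-\I\in C_c^\infty(\R^d)$, satisfying {\rm(A1)--(A3)} and $\|\u_0\|+\|\F_0-\I\|\le\eta$, such that \eqref{sys} has a smooth solution on $[0,T)$ with
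\[
\sup_{t<T}\|\u(t)\|_\infty\le\eta,\qquad \limsup_{t\uparrow T}\|\F(t)\|_\infty=\infty .
\]
In particular $\sigma(\F)$ is unbounded and $\int_0^T\|\nabla\u\|_\infty dt=\infty$.
\end{theorem}

Condition (W) allows any $w$ with $w'>0$ on a bounded interval. This gives the following.

\begin{corollary}
For every $R$ there is a smooth isotropic energy, equal to $\frac12|\F|^2$ for $|\F|\le R$, for which \eqref{sys} has smooth solutions that blow up in finite time.
\end{corollary}

\begin{remark}
For such an energy with $R>\sqrt d$, small solutions coincide with the Hookean ones. So the smallness in $H^2$ assumed in \cite[Theorem 2.1]{HW} cannot be dropped for general isotropic energies, nor replaced by smallness of the energy.
\end{remark}

By rescaling $t$ and $x$ we take $\mu=1$ and $w_0=1/\alpha$. We extend $\sigma$ smoothly to all matrices. Its derivatives of positive order are bounded, and for $|\F|\ge\sqrt d$,
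\begin{equation}\label{sig}
\sigma(\F)=\frac{w'(|\F|)}{|\F|}\F\F^T=|\F|^{\alpha-2}\F\F^T+O(1),\qquad |\sigma'(\F)|\le C|\F|^{\alpha-1}.
\end{equation}
When $d=3$, all solutions below are symmetric under $x_3\mapsto-x_3$. Every step of the construction preserves this symmetry.

\section{Estimates for the linearized system}

From now on we consider sequences of solutions on intervals $[0,T]$, $T\le1$, indexed by a parameter $N\to\infty$. Assertions are meant for large $N$. The letter $L$ denotes a fixed positive multiple of $N$. The constants $C$ and $\kappa>0$ depend only on $d$ and $w$. The constants and rates implicit in $O(\cdot)$, $o(\cdot)$ and $\asymp$ may also depend on the sequence and on the number of derivatives taken. Put
\[
\M(t)=\sup_{t'\le t}\big(\|\F\|_\infty^\alpha+\|\nabla\u\|_\infty+\|\u\|_\infty^2\big)(t').
\]
A sequence of smooth solutions is \emph{$L$-regular} if $\log\M(T)=o(N)$, $\int_0^T\M=O(N)$, the data satisfy (A1)--(A3), $(\u_0,\F_0-\I)$ is supported in the unit ball, and
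\begin{equation}\label{reg}
\begin{gathered}
\|\nabla^j(\u_0,\F_0)\|_\infty\le(j!)^2e^{(j+1)L}\quad(j\ge0),\\
\sup_{[0,T]}\big(\|\nabla\F\|_\infty+\|\nabla^2\u\|_\infty\big)\le e^L,\qquad\int_0^T\|\nabla\u\|_\infty\le L .
\end{gathered}
\end{equation}

\begin{lemma}\label{high}
For $L$-regular solutions, $\sup_t\|\partial_t^i(\u,\F-\I)\|_{H^j}\le e^{C(i+j+1)L+o(N)}$ for all $i,j\ge0$.
\end{lemma}

\begin{proof}
Let $E_j=\|\nabla^j\u\|^2+\M^{-1}\||\F|^{\alpha-1}\nabla^j(\F-\I)\|^2$, and differentiate the equations $j$ times. The top-order terms are $\sigma'(\F)\nabla^j\F$, $(\nabla^{j+1}\u)\F$, and at most $C(j+1)$ terms of size $|\nabla\u||\nabla^j(\u,\F)|$. By \eqref{sig} and Young's inequality, the first two cost $C\M E_j$ and part of the dissipation. The weight satisfies $|D_t\log|\F||\le|\nabla\u|$, and $\M$ is nondecreasing. By the Gagliardo--Nirenberg inequality and \eqref{reg}, the remaining terms are bounded in $L^2$ by $e^{L+o(N)}(\|\nabla^{j-1}(\u,\F-\I)\|+\|\nabla^j\u\|)$. Hence
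\begin{equation}\label{Ej}
E_j'+\|\nabla^{j+1}\u\|^2\le C(\M+j\|\nabla\u\|_\infty)E_j+e^{2L+o(N)}\big(E_{j-1}+\|\nabla^j\u\|^2\big),
\end{equation}
without the last term if $j=0$. The term $\|\nabla^j\u\|^2$ is the dissipation at level $j-1$. Multiplying by the integrating factor and using induction, we get
\[
E_j\le\exp\Big(C\int_0^T\M+C(j+1)L+o(N)\Big).
\]
On the other hand, \eqref{energy} and the equation for $\F$ give $\|(\u,\F-\I)\|\le e^{CL}$. Interpolating between this bound and the bound of order $j'$, with $j'$ arbitrarily large, removes the term $C\int\M=O(N)$. Time derivatives are estimated from the equations.
\end{proof}

Define
\[
\Gamma(c)=\frac{(1-\alpha)c^2-1}{(1+c^2)^2},\qquad \Gamma_0=\max\Gamma=\frac{(1-\alpha)^2}{4(2-\alpha)},\qquad\Gamma_1=\frac{(1-\alpha)^2}{4}.
\]
We will see that $\Gamma(c)$ is the growth rate of a shear layer. Since $\alpha>0$, we can fix $\Gamma_2$ with $\Gamma_1<\Gamma_2<2\Gamma_0$. With $A=\nabla\u$, the linearized system is
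\begin{equation}\label{lin}
\begin{cases}
D_tv+Av-\Delta v+\nabla\pi=\nabla\cdot(\sigma'(\F)G)+f_1,\qquad\nabla\cdot v=0,\\
D_tG+v\cdot\nabla\F=AG+\nabla v\,\F+f_2 .
\end{cases}
\end{equation}

\begin{lemma}\label{growth}
There is $\eta_0>0$, depending only on $d$ and $w$, with the following property. Let $(\u,\F)$ be $L$-regular. Suppose that for some $s\to\infty$ and on some interval $(t_0,t_1)$, possibly empty,
\begin{equation}\label{quiet}
\|\F\|_\infty^\alpha\le(1+2\eta_0)s,\qquad\|\sigma(\F)\|_{BMO}+\|\nabla\u\|_\infty+\|\u\|_\infty^2\le2\eta_0s .
\end{equation}
Let $\Lambda_*=\Gamma_2s$ on $(t_0,t_1)$ and $\Lambda_*=C\M$ elsewhere. Then solutions of \eqref{lin} satisfy
\[
\|(v,G)(t)\|\le e^{CL}\Big(e^{\int_0^t\Lambda_*}\|(v,G)(0)\|+\sup_{t'\le t}e^{\int_{t'}^t\Lambda_*}\|(f_1,f_2)(t')\|\Big).
\]
\end{lemma}

\begin{proof}
Define the displacement $\zeta$ by $D_t\zeta=A\zeta+v$, $\zeta(0)=0$. It is divergence free. Put $H=\nabla\zeta$ and $q=G+\zeta\cdot\nabla\F-H\F$. We have $\nabla v+\zeta\cdot\nabla A=D_tH+[H,A]$, and $\zeta\cdot\nabla(\nabla\cdot S)=\nabla\cdot(\zeta\cdot\nabla S-SH^T)$ for any matrix field $S$. Adding $\zeta\cdot\nabla$ of \eqref{sys} to \eqref{lin} therefore gives $D_tq=Aq+f_2$ and
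\begin{equation}\label{zeta}
D_t^2\zeta+\nabla\tilde\pi=\nabla\cdot\big(D_tH+\mathcal QH+pH^T+[H,A]-AH^T+\sigma'(\F)q\big)+f_1 .
\end{equation}
Here $\mathcal QH=\sigma'(\F)(H\F)-\sigma H^T$. The form $\mathcal QH:H'=D^2W(\F)(H\F,H'\F)$ is symmetric, with $|\mathcal Q|\le C|\F|^\alpha$ and $|D_t\mathcal Q|\le C|A||\F|^\alpha$.

The div-curl estimate of \cite{CLMS} says that
\begin{equation}\label{clms}
\Big|\int b\,\partial_j\zeta\cdot\nabla\psi\Big|\le C\|b\|_{BMO}\|\nabla\zeta\|\|\nabla\psi\|\qquad\text{if }\nabla\cdot\zeta=0 .
\end{equation}
Let $\lambda=1+\|\sigma\|_{BMO}+\|\nabla\u\|_\infty+\|\u\|_\infty^2$. The Riesz transforms are bounded on $BMO$, so $\|p\|_{BMO}\le C\lambda$.

We next bound $\mathcal Q$ from below. Write $\sigma=\sum s_ib_i\otimes b_i$ with $s_i\ge0$ and $|b_i|=1$. By (W) and the Cauchy--Schwarz inequality,
\[
\mathcal QH:H\ge\sum s_i\big(|Hb_i|^2-(2-\alpha)(b_i\cdot Hb_i)^2\big)-C|H|^2 .
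\]
Let $h_1,h_2$ be the components of $Hb_i$ and $H^Tb_i$ orthogonal to $b_i$. The bracket equals $|h_1|^2+(1-\alpha)h_1\cdot h_2-(1-\alpha)b_i\cdot H^2b_i$, and its first two terms are at least $-\Gamma_1|H|^2$. Applying \eqref{clms} to $\sigma:H^2$, we obtain
\begin{equation}\label{gard}
\int\mathcal QH:H\ge-\big(\Gamma_1\|\F\|_\infty^\alpha+C\lambda\big)\|H\|^2 .
\end{equation}

On $(t_0,t_1)$ take $\Lambda=\frac12(\Gamma_1+\Gamma_2)s$. Elsewhere take $\Lambda$ equal to a large multiple of $\M$, rounded up to a power of $2$. With $\mathbb P$ the Leray projection, set $\psi=\mathbb PD_t\zeta-\Lambda\zeta$, $Z=D_tH-\Lambda H$ and
\[
\mathcal E=\frac12\int\big(|\psi|^2+\mathcal QH:H+\Lambda|H|^2+\Lambda^2|\zeta|^2\big).
\]
For small $\eta_0$, \eqref{gard} shows that $\mathcal E$ is comparable to $\|\psi\|^2+\Lambda\|H\|^2+\Lambda^2\|\zeta\|^2$.

The gradient part of $D_t\zeta$ is that of $A\zeta$; call it $\nabla\phi$. Then $\|\nabla\phi\|\le\lambda\|\zeta\|$ and $\Delta\phi=\operatorname{tr}(HA)$, so $\|\nabla\psi-Z\|\le C\lambda\|H\|$. Also $\int D_t\nabla\phi\cdot\psi=-\int A^T\nabla\phi\cdot\psi$. We test \eqref{zeta} with $\psi$ and use \eqref{clms} for the term containing $p$. Where $\Lambda$ is constant this yields
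\begin{align*}
\mathcal E'+\|Z\|^2+2\Lambda\|\psi\|^2\le{}&2\Lambda\mathcal E+C(\lambda\|H\|+\|q\|)(\|Z\|+\lambda\|H\|)\\
&+C\lambda\Lambda\|H\|^2+C\lambda^2\|\zeta\|\|\psi\|+\|f_1\|\|\psi\| .
\end{align*}
Since $\lambda\le C\Lambda$, we get $\mathcal E'\le2(\Lambda+C\lambda)\mathcal E+C\|q\|^2+\|f_1\|^2$. For small $\eta_0$ we have $\Lambda+C\lambda\le\Lambda_*$. The jumps of $\Lambda$ cost a total factor $C\M(T)^C=e^{o(N)}$. Finally, $q$ is estimated from its transport equation, and recovering $(v,G)$ costs a factor $e^{CL}$.
\end{proof}

\section{Adding a shear layer}

\subsection{The layer equation}

Let $X(t)$ be the trajectory with $X(0)=0$, and let $\bar A(t),\bar\F(t)$ be the values of $\nabla\u,\F$ on it. For $d=3$ these matrices are block diagonal, and the vectors $\xi,e,n$ below are horizontal. For $d=2$ we put $\bar\F_{33}=1$.

A \emph{direction} is a nonzero solution of $\xi'=-\bar A^T\xi$. Let $n=\xi/|\xi|$, and let $(e,n)$ be a positive orthonormal frame of the plane. A \emph{layer} is a direction together with a solution of
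\begin{equation}\label{layer}
z'=\gamma-\nu z,\qquad\gamma=-e\cdot\big(\sigma(\tilde\F)-\sigma(\bar\F)\big)n,\qquad\tilde\F=(\I+z\,e\otimes n)\bar\F,
\end{equation}
where $\nu=n\cdot\bar An-e\cdot\bar Ae$. This says that $\tilde\F'=(\bar A+\gamma\,e\otimes n)\tilde\F$, and that the tangential traction is the same inside and outside the layer. Since $\tilde\F^Tn=\bar\F^Tn$ and $\alpha<1$, (W) gives
\begin{equation}\label{gam}
|\gamma|+|\partial_z\gamma|+|\partial_z^2\gamma|\le C|\bar\F|^\alpha ,
\end{equation}
however large $z$ is. For $\omega\in[0,1]$, let $z(t;\omega)$, $\gamma(t;\omega)$ denote the solution with initial value $\omega z(0)$. Then $z(t;\omega)$ is monotone in $\omega$ and lies between $0$ and $z(t)$.

Put $y=|\bar\F^Tn|$. We call $\bar c=y^{-2}e\cdot\bar\F\bar\F^Tn$ the \emph{slope} of the direction. The slope inside the layer is $c=\bar c+z$. Write $\tau(c)=e\cdot\sigma(\tilde\F)n$, which also depends on $y$ and $\bar\F_{33}$. With $\beta=e\cdot(\bar A+\bar A^T)n$ we have $\bar c'=\beta-\nu\bar c$, and so
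\begin{equation}\label{ceq}
c'=\mathfrak t-\tau(c)-\nu c,\qquad\mathfrak t=\beta+\tau(\bar c),\qquad\gamma=\tau(\bar c)-\tau(c).
\end{equation}
Suppose that $y\to\infty$ and $\bar\F_{33}\asymp1$. Then $|\tilde\F|^2=y^2(1+c^2)+O(1)$. With $f(c)=c(1+c^2)^{\alpha/2-1}$, we get uniformly in $c$
\[
\tau=y^\alpha f(c)(1+o(1)),\qquad\partial_c\tau=y^\alpha\big(f'(c)+o(1)(1+c^2)^{\alpha/2-1}\big).
\]
The logarithmic derivatives of $y$ and $\bar\F_{33}$ are $O(|\bar A|)$, so
\begin{equation}\label{geq}
\gamma'=-\partial_c\tau(c)\,\gamma+O(y^\alpha|\bar A|).
\end{equation}
The odd function $f$ increases on $[0,c_*]$, where $c_*=(1-\alpha)^{-1/2}$, and then decreases to zero. Moreover $-f'(c)=(1+c^2)^{\alpha/2}\Gamma(c)$. We call a slope \emph{unstable} if $|c|>c_*$, and \emph{admissible} if $\Gamma(c)>\Gamma_2/2$.

\subsection{From layers to exact solutions}

\begin{proposition}\label{insert}
Let $(\u,\F)$ be $L$-regular, with $\int_{[0,T]\setminus[t_0,t_1]}\M\le L$. Consider a layer with $\sup|z|\le e^{o(N)}$ and $\int_0^T|\tilde\F|^\alpha=O(N)$. Assume one of the following.
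\begin{itemize}
\item[(i)] $t_0=t_1=0$. In this case put $m\equiv1$.
\item[(ii)] Condition \eqref{quiet} holds, and uniformly on $[t_0,t_1]$ we have $|\bar A|=o(s)$, $|\bar\F|^\alpha/s\to1$, $\bar\F_{33}\asymp1$, $z\to0$ and $\bar c\to c_\infty$, with $c_\infty$ admissible. In this case put
\[
m(t)=\exp\big(-s\Gamma(c_\infty)\,|[t,T]\cap[t_0,t_1]|\big).
\]
\end{itemize}
Let $\omega:\R^{d+1}\to[0,1]$ be even in each variable and supported in $[-1,1]^{d+1}$, with $\omega(0)=1$ and $|\nabla^j\omega|\le(j!)^2e^{jL}$. Then there are $CL$-regular solutions $(\u^+,\F^+)$ on $[0,T]$ and maps $\Psi(t,x)\in\R^{d+1}$ with the following properties.
\begin{itemize}
\item[(a)] The data differ from $(\u_0,\F_0)$ only for $|x|\le e^{-L}$, and by at most $e^{CL}m(0)$.
\item[(b)] With errors at most $e^{-L}$ on $[0,T]\times\R^d$,
\[
\u^+\approx\u,\qquad\nabla\u^+\approx\nabla\u+\gamma(t;\omega\circ\Psi)\,e\otimes n,\qquad\F^+\approx\F+z(t;\omega\circ\Psi)(e\otimes n)\bar\F .
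\]
\item[(c)] With errors at most $e^{-L}$, $\bar A^+\approx\bar A+\gamma\,e\otimes n$ and $\bar\F^+\approx\tilde\F$.
\item[(d)] If $\chi_0\in C_c^\infty(-1,1)$, $0\le\chi_0\le1$, and $\chi$ is the tensor product of $d+1$ copies of $\chi_0$, then $\|\chi\circ\Psi(t)\|_{BMO}\le C\|\chi_0\|_{BMO}+o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
We use three scales, $\rho=e^{-C_1L}$, $\delta=\rho^{C_2}$ and $h=\delta^{C_3}$, where $C_1,C_2,C_3$ are chosen large in this order. The perturbation is a stack of layers of diameter $\rho$, period $h$ and volume fraction $\delta$. The fast variable is $\theta\in\R/\mathbb Z\simeq[-\frac12,\frac12)$, and $\langle\cdot\rangle$ is the mean in $\theta$.

\emph{Step 1. The leading profile.} Let $Y(t,\cdot)$ be the inverse of the flow map of $\u$, and $\varphi^0=n(0)\cdot Y$. Extend $n$ as $\nabla\varphi^0/|\nabla\varphi^0|$, and let $\perp$ denote the projection orthogonal to $n$. Let $P^\ast(t,x,\theta)$ solve
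\begin{equation}\label{Ploc}
D_tP=\nabla\u\,P-\big[(\sigma(\F+P)-\sigma(\F))n\big]^\perp\otimes(\F+P)^Tn,
\end{equation}
with initial value $z(0)\omega(x/\rho,\theta/\delta)(e\otimes n)(0)\F_0$. On $X(t)$ the solutions with such data are $z(t;\omega)(e\otimes n)\bar\F$. We claim that the linearization of \eqref{Ploc} at any of these has a propagator bounded by
\begin{equation}\label{prop}
e^{CL}m(t)/m(t')\qquad(t'\le t).
\end{equation}
The norm of the linearized operator is at most $C\M$, for the same reason as in \eqref{gam}. This suffices outside $[t_0,t_1]$. On $[t_0,t_1]$ the operator is within $o(s)$ of
\[
P\mapsto-[(\sigma'(\bar\F)P)n]^\perp\otimes\bar\F^Tn .
\]
Up to $o(s)$, the nonzero eigenvalues of this map are $s\Gamma(c_\infty)$ and, if $d=3$, $-s/(1+c_\infty^2)$. The map has norm $O(s)$ and varies by $o(s)$ on time intervals of length $O(1/s)$. Since $s(t_1-t_0)=O(N)$, its propagator is at most $e^{s\Gamma(c_\infty)(t-t')+o(N)}$. This proves \eqref{prop}.

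Integrating \eqref{layer} backward from $t_1$ gives $|z|\le e^{CL}m$. On the support of $P^\ast$, the coefficients of \eqref{Ploc} are within $\rho e^{CL}$ of their values at $X(t)$, and the right side vanishes at $P=0$. Duhamel's formula and a continuity argument give
\begin{equation}\label{compare}
|P^\ast-z(t;\omega(Y/\rho,\theta/\delta))(e\otimes n)\bar\F|\le\rho e^{CL}m,
\end{equation}
and \eqref{prop} holds along all these trajectories. Differentiating \eqref{Ploc} and using Lemma \ref{high}, we see that each derivative of $P^\ast$ in $(t,x)$ costs $e^{CL}/\rho$, and each derivative in $\theta$ costs $e^{CL}/\delta$. Note that $P^\ast=0$ for $|\theta|>\delta$.

\emph{Step 2. A class of profiles.} Let $\ell(t)=\rho^2\exp(-C\int_0^t\|\nabla\u\|_\infty)$ with $C$ large. Call $g(t,x,\theta)$ \emph{tame} if there is $C'$ such that for all $i,j,k$,
\begin{equation}\label{tame}
\ell(t)^{2i+j}(\rho\delta)^k\sup_\theta\|\partial_t^i\nabla^j\partial_\theta^kg(t,\cdot,\theta)\|\le e^{C'N+o(N)} .
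\end{equation}
Let $b(t)$ be a product of fixed powers of $\rho$ and $m(t)$. Say that $g$ has \emph{order $b$} if it is tame and $\sup_\theta\|g(t,\cdot,\theta)\|\le b(t)e^{o(N)}$. In that case the left side of \eqref{tame} is at most $b(t)e^{o(N)}$ for all $i,j,k$. This follows by interpolation with derivatives of arbitrarily high order, on time intervals of length $\ell^2$. So a derivative in $(t,x)$, or the passage to the supremum norm, costs $\rho^{-C}$, and a derivative in $\theta$ costs $(\rho\delta)^{-1}$. These costs do not depend on $C'$.

Products and derivatives of tame functions are tame. Solutions of \eqref{lin} with tame data and sources are also tame. Indeed, Lemma \ref{growth} gives the bound for $j=0$. For $j\ge1$ we repeat the derivation of \eqref{Ej}. The term $C\M$ does not depend on $j$, and the term $Cj\|\nabla\u\|_\infty$ is absorbed by $\ell^{2j}$. By Lemma \ref{high}, each derivative that falls on a coefficient costs $e^{CL}\ll1/\ell$. Time derivatives follow from the equations. The same holds for transport by $\u$ and, using \eqref{prop}, for the linearization of \eqref{Ploc}.

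Since $2\Gamma(c_\infty)>\Gamma_2$, Lemma \ref{growth} now gives the following rule:
\begin{equation}\label{rule}
\text{data and sources of order $bm^2$ in \eqref{lin} give solutions of order $\rho^{-C}bm^2$,}
\end{equation}
for $b$ independent of $t$.

\emph{Step 3. The ansatz.} We seek
\[
\u^{a}=U(t,x)+V(t,x,\varphi/h),\qquad\F^{a}=S(t,x)+P(t,x,\varphi/h),
\]
with $\nabla\cdot U=0$ and $\langle P\rangle=0$. Put $n=\nabla\varphi/|\nabla\varphi|$ and $\tn=\nabla+h^{-1}\nabla\varphi\,\partial_\theta$. For a vector $g(t,x,\theta)$ with $\langle g\rangle=0$, define
\begin{equation}\label{V}
V=h^2\,\tn\cdot\frac{\partial_\theta^{-2}g\otimes n-n\otimes\partial_\theta^{-2}g}{|\nabla\varphi|^2},
\end{equation}
and take $-g\cdot n$ as the oscillating pressure. Then $\tn\cdot V=0$. Moreover $V$, $h^{-1}V\cdot\nabla\varphi$ and $\tn V-g^\perp\otimes n$ each carry a factor $h$.

Let $\mathcal N=\tn V\,P-V\cdot\tn P$ and $D_U=\partial_t+U\cdot\nabla$. Separating means and oscillations, we see that \eqref{sys} holds if the following residuals vanish:
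\begin{align*}
R_1&=\Big(\mathbb P\big[D_UU-\Delta U-\nabla\cdot\langle\sigma(S+P)-V\otimes V\rangle\big],\ D_US-\nabla U\,S-\langle\mathcal N\rangle\Big),\\
R_2&=D_U\varphi,\\
R_3&=g+\big(\sigma(S+P)-\langle\sigma(S+P)\rangle\big)n+h\mathcal B,\\
R_4&=D_UP-\nabla U\,P-\tn V\,S+V\cdot\nabla S-\mathcal N+\langle\mathcal N\rangle .
\end{align*}
Here $R_3$ is $-h|\nabla\varphi|^{-1}\partial_\theta^{-1}$ applied to the oscillating part of the momentum equation. The expression $\mathcal B$ is local in $(t,x)$, has no negative powers of $h$, involves a fixed number of derivatives, and vanishes when $(P,g)=0$.

To define the initial deformation, let $V_0$ be \eqref{V} with $\varphi=n(0)\cdot x$ and $g=g_0=z(0)(\omega-\langle\omega\rangle)e(0)$, where $\omega=\omega(x/\rho,\theta/\delta)$. Solve $\partial_\varsigma\mathsf G+V_0\cdot\tn\mathsf G=\tn V_0\,\mathsf G$ from $\mathsf G=\F_0$ at $\varsigma=0$ up to $\varsigma=1$, and put $\F_0^+=\mathsf G(x,n(0)\cdot x/h)$. This is the push-forward of $\F_0$ by a volume-preserving flow, so it satisfies (A1)--(A3).

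In the variables $(x,\theta)$ the transport field carries a factor $h$, and $g_0\otimes n$ is nilpotent. Hence $\mathsf G-(\I+g_0\otimes n)\F_0$ has order $h\delta^{-C}m(0)$. The part of $\mathsf G$ that is linear in $z(0)$ has mean zero, so $\langle\mathsf G\rangle-\F_0$ has order $h\delta^{-C}m(0)^2$. The standard Gevrey estimates for flows and compositions give the first bound of \eqref{reg} for $\F_0^+$, with $CL$ in place of $L$. We require $U=\u_0$, $\varphi=\varphi^0$ and $S+P=\mathsf G$ at $t=0$.

\emph{Step 4. Reduction of the residuals.} Start with $(U,S,\varphi)=(\u,\F,\varphi^0)$, $P=P^\ast-\langle P^\ast\rangle$, and $g$ such that $R_3=h\mathcal B$. Recall that $P^\ast$ lives on $|\theta|\le\delta$, and that $(P,g)$ enters $R_1$ quadratically. Thus, with $b=\delta\rho^{-C}$,
\begin{equation}\label{res}
R_1,R_2\text{ have order }bm^2,\qquad R_3,R_4\text{ have order }bm .
\end{equation}
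The errors in the initial values of $S$ and $P$ have orders $bm(0)^2$ and $bm(0)$.

Suppose that \eqref{res} holds for some $b\le\delta\rho^{-C}$. Suppose also that the corrections made so far have order $\delta\rho^{-C}m^2$ in $(U,S,\varphi)$ and order $\delta\rho^{-C}m$ in $(P,g)$. We make three corrections in turn. Each uses the current residuals and removes the current error in the initial values.

First, correct $(U,S)$ by solving \eqref{lin} with source $-R_1$. By \eqref{rule}, the increment has order $\rho^{-C}bm^2$. Second, correct $\varphi$ by solving $D_t\hat\varphi=-R_2$. This increment has the same order. After these two corrections $R_3,R_4$ have order $\rho^{-C}bm$.

Third, correct $(P,g)$ by solving the linearization of $R_3=R_4=0$ in $(P,g)$. We drop the terms with a factor $h$, and evaluate the coefficients at $(\u,\F,\varphi^0,P^\ast)$ and $g=-(\sigma(\F+P^\ast)-\sigma(\F))n$. After the increment of $g$ is eliminated, this is the linearization of \eqref{Ploc}, plus mean values that keep $\langle P\rangle=0$. On functions of mean zero, these mean values are integrals over $|\theta|\le\delta$. They have norm at most $\delta e^{CL}$ on $L^\infty_\theta$, so \eqref{prop} still holds. The increments have order $\rho^{-C}bm$ and are supported where $Y\in[-\rho,\rho]^d$.

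Every term left in the residuals contains one of these increments. It also contains one of three small factors: a correction of order $\delta\rho^{-C}$, an integral over $|\theta|\le\delta$, or $h\delta^{-C}$. The terms left in $R_1$ and $R_2$ still carry $m^2$. So \eqref{res} holds with $b$ replaced by $\delta\rho^{-C}b$, where $C$ is the same in every round.

After $k$ rounds, with $k$ fixed, we substitute $\theta=\varphi/h$. The pair $(\u^a,\F^a)$ solves \eqref{sys} up to errors of size $h^{-C}\delta^{k/2}$ in $L^2$. This includes the terms $h^{-1}R_2\partial_\theta(V,P)$.

\emph{Step 5. The exact solution.} Let $\u_0^+-\u_0$ be the convolution of $\u^a(0)-\u_0$ with a kernel of width $h^2$. We take the kernel radial, compactly supported and of Gevrey class $2$, with integral one and vanishing moments of orders $1,\dots,k$. Then $\|\u_0^+-\u^a(0)\|\le h^{k/2-C}$. Also (a) holds, and so does the first bound of \eqref{reg} with $CL$.

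Let $(\u^+,\F^+)$ be the solution with these data, and let $E=(\u^a-\u^+,\F^a-\F^+)$. As long as $\|E\|_{H^4}\le1$, this solution is $C'N$-regular. Here and below $C'$ is independent of $k$. Lemma \ref{high} gives $\|E\|_{H^{16}}\le e^{C'N}$, and hence $\|E\|_{H^4}\le e^{C'N}\|E\|^{3/4}$. Now $E$ solves \eqref{lin} around $(\u^+,\F^+)$, with sources consisting of the residual and terms quadratic in $E$. Lemma \ref{growth}, with an empty interval $(t_0,t_1)$, gives
\[
\sup\|E\|\le e^{C'N}\big(\delta^{k/2}+\sup\|E\|^{3/2}\big).
\]
For large $k$, a continuity argument shows that the solution exists on $[0,T]$ with $\|E\|_{H^4}\le h^3$. Together with \eqref{compare} and \eqref{gam}, this gives the $CL$-regularity. It also gives (b), with $\Psi=(Y/\rho,\theta/\delta)$ and $\theta=\varphi/h$ modulo $1$.

For (c), note that along the flow of $\u^+$ the derivative of $Y$ is at most $\delta\rho^{-C}$, and that of $\varphi$ is at most $h^2\rho^{-C}$. Hence $|\Psi|\le\delta^{1/2}$ on the new central trajectory. By \eqref{prop}, $z(t;\cdot)$ and $\gamma(t;\cdot)$ have Lipschitz constants at most $e^{CL}$, and (c) follows.

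For (d), the periodic extension of $\chi_0(\theta/\delta)$ has $BMO$ norm at most $C(\|\chi_0\|_{BMO}+\delta)$. On a ball of radius $\rho e^{CL}$ about $X(t)$, the gradient of each of $Y_1,\dots,Y_d,\varphi$ is constant up to a relative error $o(1)$. So near the support of $\chi\circ\Psi$, each of these functions agrees with an affine function composed with a $2$-bi-Lipschitz map of $\R^d$. Such maps change $BMO$ norms by a bounded factor. The $BMO$ norm of a product of functions with values in $[0,1]$ is at most $C$ times the sum of their $BMO$ norms. This proves (d).
\end{proof}

\section{Amplification of the stress and blow-up}

\subsection{Pairs of layers}

We first describe the layers in the limit where $\bar\F$ has rank one, with range spanned by a vector $B$. The slope of a direction is then the cotangent of the angle from $e$ to $B$. A shear that changes the slope of its own direction from $a$ to $b$ acts on the slopes of all directions by
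\begin{equation}\label{aff}
x\mapsto b+\frac{1+b^2}{1+a^2}(x-a).
\end{equation}
For unstable $a$, let $a^\flat\in(-c_*,c_*)$ be the other root of $f(c)=f(a)$. Put $\varrho(a)=(1+(a^\flat)^2)/(1+a^2)$, so that $a^\flat=a\varrho^{1-\alpha/2}$.

A \emph{move} $(a,b)$ consists of two layers with unstable initial slopes $a$ and $b$. In the outer layer, $c$ passes from $a$ to $a^\flat$. We call this the \emph{flip}. It changes the slope of the inner direction to $\bar b=a^\flat+\varrho(a)(b-a)$. The inner layer ends at the unstable root $b^\sharp$ of $f(c)=f(\bar b)$. We use two kinds of moves.

\emph{Large moves.} As $a$ runs from $c_*$ to $\infty$, $\varrho(a)$ runs from $1$ to $0$. Choose $c_1>c_*$ with $\varrho(c_1)^{-\alpha/2}=2$. For $(a,b)=(-c_1,c_1)$ we get $\bar b=0$. So the flip removes the load from the inner layer, and a small change of $b$ makes $b^\sharp$ as large as we wish.

\emph{Small moves.} These have $b$ close to $a$. They are needed because $\pm c_1$ may fail to be admissible.

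\begin{lemma}\label{moves}
For every small $\vartheta>0$ there are finitely many moves $(a_j,b_j)$, $1\le j\le J_0$, with the following properties. We have $|b_j-a_j|=\vartheta$, and the $a_j$ lie in a compact set of unstable slopes independent of $\vartheta$. Take the slope $a_j$ or $b_j$ just before move $j$, or the slope $\pm c_1$ after move $J_0$, and pull it back through the preceding moves. Then it is unstable before each of these moves, and admissible before the first.
\end{lemma}

\begin{proof}
By \eqref{aff}, the move $(a,b)$ acts by
\[
x\mapsto b^\sharp+\varrho(a)\frac{1+(b^\sharp)^2}{1+\bar b^2}(x-b),
\]
which is the identity if $b=a$. Let $a>c_*$. As $b$ increases through $a$, the positive number $\bar b$ increases and the positive number $b^\sharp$ decreases, both at a nonzero rate. So for bounded $x$ the move $(a,a+\vartheta)$ acts by $x\mapsto x+\vartheta(k_1x+k_2)+O(\vartheta^2)$, with $k_1(a)<0$. Its mirror image $(-a,-a-\vartheta)$ has the same $k_1$ and the opposite $k_2$. Their composition is $x\mapsto(1+2\vartheta k_1)x+O(\vartheta^2)$. The sign of $\vartheta$ can also be reversed.

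Let $c_0>c_*$ be the point where $\Gamma=\Gamma_0$. We apply $O(1/\vartheta)$ such pairs, each time with $a$ equal to the image of $c_0$ under the preceding dilations. This carries $\pm c_0$ to $\pm c_1+O(\vartheta)$, within $O(\vartheta)$ of the segments joining them. All the pulled-back slopes stay $O(\vartheta)$-close to these two paths.
\end{proof}

We fix $\vartheta$ small enough for Lemma \ref{moves} and for Step 2 below. This choice depends only on $\alpha$. Put
\[
Q_0=J_0+2/\alpha+1,\qquad Q=Q_0+3,
\]
and fix an integer $J\ge J_0+2(Q_0+1)/\alpha$. The moves $J_0+1,\dots,J$ are large moves. Finally, fix an even $\chi_0$ as in Proposition \ref{insert}(d), of Gevrey class $2$, with $\chi_0(0)=1$ and with $\|\chi_0\|_{BMO}$ sufficiently small in terms of $\eta_0$. A mollified truncation of a small multiple of $\log(1/|x|)$ will do.

\subsection{The iteration}

\begin{definition}
An \emph{$\varepsilon$-state} is a smooth solution on $[0,T]$, $T\le1$, together with a time $t_0\in[0,T)$. With $s=|\bar\F(t_0)|^\alpha$ and $N=s(T-t_0)$, it must satisfy the following.
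\begin{itemize}
\item[(S1)] The data satisfy {\rm(A1)--(A3)} and equal $(0,\I)$ outside the unit ball, and \eqref{reg} holds with $L=\varepsilon N$.
\item[(S2)] $\log s\le\sqrt N$, $\M(T)\le C_*s$, $\int_0^{t_0}\M\le\varepsilon N$ and $|\log\bar\F_{33}|\le1-1/N$.
\item[(S3)] On $[t_0,T]$, \eqref{quiet} holds with $\eta_0$ in place of $2\eta_0$, and $|\bar A|\le sN^{-Q}$.
\end{itemize}
Here $C_*$ is a large constant depending only on $d$ and $w$.
\end{definition}

\begin{proposition}\label{step}
For every sufficiently small $\varepsilon>0$ there is $N_0(\varepsilon)\ge\varepsilon^{-2}$ with the following property. Given an $\varepsilon$-state with $N\ge N_0(\varepsilon)$, there is an $\varepsilon/2$-state with the same $T$, with $t_0^+\ge(t_0+T)/2$ and $N^+\ge2N$, such that
\begin{gather}
\|(\u_0^+-\u_0,\F_0^+-\F_0)\|_{C^j}\le C_je^{-\kappa N+C(j+1)\varepsilon N}\qquad(j\ge0),\label{data}\\
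\sup_{[0,T]}\|\u^+-\u\|_\infty+\sup_{[0,t_0]}\|(\nabla\u^+-\nabla\u,\F^+-\F)\|_\infty\le e^{-\varepsilon N/2}.\label{close}
\end{gather}
The constants $\kappa,C,C_j$ do not depend on $\varepsilon$.
\end{proposition}

\begin{proof}
It suffices to treat an arbitrary sequence of $\varepsilon$-states with $N\to\infty$. Note that $s\ge N$.

\emph{Step 1. Parameters.} Put $K=N^{2/(3+\alpha)}$ and $\tilde K=K^{1+\alpha}\log N$. Since $\alpha<1$,
\begin{equation}\label{K}
K^{1+\alpha}\ll\tilde K\ll N\ll K^2 .
\end{equation}
Let $r_i=sK^{\alpha(i-J_0)_+}$ for $0\le i\le J$. With a large constant $\Theta=\Theta(\varepsilon)$, define
\[
T_J=T-\Theta N/r_J,\qquad T_{i-1}=T_i-\tilde K/r_{i-1},\qquad t_1=T_0,\qquad t_0^+=T_J .
\]
Then $r_i(T-T_i)=o(N)$ for $i<J$. In particular $s(t_1-t_0)=N-o(N)$.

We add the $2J$ layers one at a time by Proposition \ref{insert}, and bars always refer to the current solution. Each addition multiplies $L$ by a constant, so $\varepsilon N\le L\le C\varepsilon N$ throughout. The errors $e^{-L}$ are smaller than every power of $1/N$ and $1/s$, and we do not mention them again.

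We show that after $i$ moves, on $[T_i,T]$, the ratio $|\bar\F|^\alpha/r_i$ tends to a positive constant depending only on $\alpha$ and $i$, and
\begin{equation}\label{noise}
|\bar A(t)|\le O(sN^{-Q})\prod_{j=1}^i\big(1+r_{j-1}(T-t)\big).
\end{equation}
For $i=0$ this follows from (S3). Each factor in the product is $O(N)$. By \eqref{K}, the $j$th factor is bounded if at least $2/\alpha$ of the moves $j,\dots,i$ are large. So at most $Q_0$ factors are unbounded, however large $J$ is, and \eqref{noise} implies
\begin{equation}\label{rest}
|\bar A|=O(sN^{-3})\ \text{ on }[T_i,T],\qquad\int_{T_i}^T|\bar A|=O(N^{-2}).
\end{equation}
Thus bounded slopes are constant on $[T_i,T]$, up to $o(1)$.

\emph{Step 2. Move $i$ on $[T_{i-1},T]$.} Write $r=r_{i-1}$ and $t_f=T_i-K/r$, and let $(a,b)$ be the move. We specify each layer at one instant and solve \eqref{layer} in both time directions. Step 3 shows that the layer can be added.

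\emph{The outer layer.} Take the direction with slope $a$ at time $T_{i-1}$, and set $c(t_f)=c_*\operatorname{sign}a$. In the time variable $y^\alpha(t-t_f)$, with $y$ frozen at $t_f$, \eqref{ceq} is an $o(1)$ perturbation of $\dot c=f(a)-f(c)$. The solution of the latter runs from the hyperbolic equilibrium $a$ to the hyperbolic equilibrium $a^\flat$. Since $z=0$ is an exact solution, $z=O(e^{-\kappa r(t_f-t)})$ before $t_f$. After $t_f$, \eqref{geq} gives
\[
|\gamma(t)|\le O(r)e^{-\kappa r(t-t_f)}+O(r)\int_{t_f}^te^{-\kappa r(t-t')}|\bar A(t')|\,dt' .
\]
As $r_{j-1}\le r$ for $j<i$, the convolution preserves the bound \eqref{noise} for $i-1$. So that bound still holds on $[T_i,T]$ after this layer is added.

\emph{The inner layer of a small move.} Take the direction with slope $b$ at time $T_{i-1}$. Let $c(T)=b^\sharp+o(1)$ be the unstable root of $\gamma(T)=0$. The angle between the two layers stays below $C\vartheta$, and the flip does not change the traction across the outer layer. Hence for bounded $c$, the right side of \eqref{ceq} differs from $y^\alpha(f(a)-f(c))$ by at most $C\vartheta y^\alpha$. The point $a$ is attracting backward in time, so $|c-a|\le C\vartheta$ on $[T_{i-1},T]$. Before the flip $\bar c$ is also close to $a$, so $z$ decays backward in time at a rate $\asymp r$.

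\emph{The inner layer of a large move.} Set $c(T)=K$. By the intermediate value theorem, choose the direction so that $\bar c(T)\asymp K^{\alpha-1}$ and $\gamma(T)=0$. By \eqref{aff}, its slope at time $T_{i-1}$ is $c_1+o(1)$. We follow \eqref{ceq} backward through three intervals.
\begin{itemize}
\item[(I)] On $[t_f+\sqrt K/r,T]$ we have $\mathfrak t=O(rK^{\alpha-1})$ and $\int|\nu|=o(1)$. Also $\tau(c)=O(rK^{\alpha-1})$ while $c\asymp K$. The interval has length $O(NK^{-\alpha}/r)$. So any solution with $c\asymp K$ changes by $O(N/K)+o(K)=o(K)$.
\item[(II)] For $|t-t_f|\le\sqrt K/r$ we have $\mathfrak t-\tau=O(r)$ and $\int|\nu|\le C$. So $c$ is multiplied by a factor between $1/C$ and $C$, up to an error $O(\sqrt K)$.
\item[(III)] On $[T_{i-1},t_f-\sqrt K/r]$, for $0<z\le CK$,
\begin{equation}\label{run}
z'=y^\alpha\big(f(c_1)-f(c_1+z)\big)(1+o(1)).
\end{equation}
So backward in time $z$ decreases to $1$ within a time $\asymp K/r$, and then decays at a rate $\asymp r$.
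\end{itemize}

For both kinds of move, $\partial_c\tau(c)\le0$ on $[T_i,T]$ and $\gamma(T)=0$. Integrating \eqref{geq} backward gives $|\gamma(t)|\le O(r)\int_t^T|\bar A|$. This proves \eqref{noise} for $i$. The claim on $|\bar\F|$ follows from $|\tilde\F|^2=y^2(1+c^2)+O(1)$.

The move is active only on an interval $[T_i-O(K/r),T_i]$. On the earlier part of $[T_{i-1},T_i]$, which we call the \emph{pause}, both layers have $|z|\le e^{-K}$. At time $T_{i-1}$ they have $|z|\le e^{-\kappa\tilde K}$.

\emph{Step 3. The earlier history of a layer.} We follow a layer of move $i$ backward from $T_{i-1}$, starting with its direction. Through a small move its slope is pulled back as in Lemma \ref{moves}, up to $o(1)$.

Consider a large move, and let $c$ be the slope inside its inner layer. Let $x$ be the cotangent of the angle from that layer to ours. Both $x$ and $c$ solve $x'=\beta+\gamma-\nu x$, with the coefficients of the inner layer. So $x-c$ changes only by a bounded factor. At the end of the move $x=O(1)$ and $c\asymp K$, while at its start $c=O(1)$. Hence $|x|\asymp K$ at the start, and the slope of our layer there is $c_1+o(1)$.

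By Lemma \ref{moves}, our slope therefore tends to an unstable value in every earlier pause, and to an admissible value on $[t_0,t_1]$. Going backward through a pause, $|z|$ is multiplied by at most $e^{-\kappa\tilde K}$. Through the active part of move $j$, \eqref{gam} shows that it is multiplied by at most $\exp O(r_jK/r_{j-1})=e^{o(\tilde K)}$. So $|z|\le e^{-\kappa\tilde K}$ on $[t_0,T_{i-1}]$, with a smaller $\kappa$. On $[0,t_0]$ we have
\begin{equation}\label{seed}
|z|\le e^{CL}m(0),\qquad e^{CL}m(0)\le e^{-\Gamma_2N/4},
\end{equation}
if $\varepsilon$ is small.

In particular, Proposition \ref{insert}(b) and \eqref{gam} show that condition (ii) persists as layers are added. They also show that, after $t_1$, $\M=O(r_j)$ until move $j+1$ becomes active. Here we use $|(\I+z(t;\omega)e\otimes n)\bar\F|\le\max(|\bar\F|,|\tilde\F|)$. Before the last layer is added, we thus have
\[
\int_{t_1}^T\M=O\Big(K^{1+\alpha}+\sum_{j<J}r_j(T-T_j)\Big)=o(N).
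\]
Every layer has $|z|=O(K)$ and $\int|\tilde\F|^\alpha=O(N)$. So Proposition \ref{insert} applies to all $2J$ layers. For all but the last we take $\omega=\chi$.

\emph{Step 4. The last layer.} Let $K_1\asymp K$ be the linear growth rate in \eqref{run}, multiplied by the time from $z=1$ to $t_f$. By \eqref{gam}, $z(t;\omega)\asymp\omega z(t)$ until $z$ reaches $1$. By \eqref{run}, $z(t;\omega)$ then grows exponentially up to size $1$, and linearly afterward. At time $t_f-\sqrt K/r$ we obtain
\[
z(t;\omega)/z(t)=(1+K_1^{-1}\log\omega)_++o(1),
\]
uniformly in $\omega\in(0,1]$. By (I), (II) and monotonicity in $\omega$, this persists up to time $T$.

We take $\omega=\chi_1e^{-K_1(1-\chi)}$, where $\chi_1$ is a fixed even Gevrey cutoff equal to $1$ on the support of $\chi$. Then $z(t;\omega)=K(\chi+o(1))$ on $[T_J,T]$. Let $s^+=|\bar\F^+(T_J)|^\alpha$. By Proposition \ref{insert}(b), on $[T_J,T]\times\R^d$,
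\[
|\F^+|^\alpha=s^+\big((\chi\circ\Psi)^\alpha+o(1)\big),\qquad\sigma(\F^+)=s^+\big((\chi\circ\Psi)^\alpha e\otimes e+o(1)\big),
\]
and $|\nabla\u^+|+|\u^+|^2=O(r_{J-1})=o(s^+)$.

\emph{Step 5. The new state.} We have $\kappa\Theta N\le N^+\le C\Theta N$. By Jensen's inequality, $\|(\chi\circ\Psi)^\alpha\|_{BMO}\le C\|\chi\circ\Psi\|_{BMO}^\alpha$. So Step 4, Proposition \ref{insert}(d) and the choice of $\chi_0$ give the first part of (S3). The choice of $J$ gives $r_J\ge sN^{Q_0+1}$. Hence by \eqref{rest}, $|\bar A^+|=O(s^+N^{-Q-1})$, which is the second part of (S3).

By (II), $\M^+(T)\le Cs^+$ with $C$ independent of $C_*$. This fixes $C_*$. Moreover $\int_0^{T_J}\M^+\le CN$, and the new solution is $C\varepsilon N$-regular. For large $\Theta$, (S1) and the integral bound in (S2) therefore hold with $\varepsilon/2$, and $N^+\ge2N$. We also have $\log s^+\le\sqrt N+O(\log N)\le\sqrt{N^+}$. The layers change $\bar\F_{33}$ only by $O(e^{-\varepsilon N})$. So we have an $\varepsilon/2$-state.

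Estimate \eqref{close} follows from \eqref{seed} and Proposition \ref{insert}(b). For \eqref{data}, interpolate between the bound in Proposition \ref{insert}(a) and the bound of order $2j$ in \eqref{reg}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Fix a small $\varepsilon_1$. We first construct $\varepsilon_1$-states with arbitrarily large $N$. Apply Proposition \ref{insert}(i) to the equilibrium $(0,\I)$, with
\[
T=N^{-Q},\qquad z(0)^\alpha=N^{Q+1},\qquad\omega=\chi,
\]
and with $L$ a small multiple of $\varepsilon_1N$. By \eqref{gam}, $\gamma$ is bounded, so $z(t;\omega)=\omega z(0)+o(1)$. The new solution has $\|\nabla\u\|_\infty\le C$ and
\[
\sigma=N^{Q+1}\big((\chi\circ\Psi)^\alpha e\otimes e+o(1)\big).
\]
As in Step 5 above, it is an $\varepsilon_1$-state with $t_0=0$ and parameter $N(1+o(1))$. By (a) and (b), its velocity tends to zero uniformly, and $\|(\u_0,\F_0-\I)\|\to0$.

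Take one such state with $N\ge N_0(\varepsilon_1)$, and apply Proposition \ref{step} repeatedly. An $\varepsilon/2$-state is also an $\varepsilon$-state. So we can keep $\varepsilon$ fixed until $N\ge N_0(\varepsilon/2)$, and then halve it. This gives states $(\u^k,\F^k,t_0^k)$ on a fixed interval $[0,T]$, with
\[
\varepsilon_k\to0,\qquad N_{k+1}\ge2N_k,\qquad\varepsilon_kN_k\ge\sqrt{N_k},\qquad t_0^k\uparrow T .
\]
By \eqref{data}, the data converge in every $C^j$. The limit equals $(0,\I)$ outside the unit ball and satisfies (A1)--(A3).

By \eqref{close}, $\u^k$ converges uniformly on $[0,T]\times\R^d$, and $(\nabla\u^k,\F^k)$ converges uniformly on $[0,T']\times\R^d$ for each $T'<T$. The solutions are therefore bounded in every $H^j$ on $[0,T']$. So the limit $(\u,\F)$ is a smooth solution on $[0,T)$. Again by \eqref{close},
\[
\|\F(t_0^k)\|_\infty\ge s_k^{1/\alpha}-\sum_{l\ge k}e^{-\sqrt{N_l}/2}\longrightarrow\infty ,
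\]
since $s_k\ge N_k$. If $N_1$ is large enough, then $T$, $\sup\|\u\|_\infty$ and $\|\u_0\|+\|\F_0-\I\|$ are as small as we wish. The last sentence of the theorem follows from \eqref{sig} and the equation for $\F$.
\end{proof}

\end{document}
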